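\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\GC}{\mathsf{GC}}
\newcommand{\Ga}{\Gamma}
\newcommand{\be}{\beta}
\newcommand{\p}{\partial}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Aut}{\mathrm{Aut}}

\begin{document}

\title{Ribbon graphs, trivalent graph cohomology\\ and diffeomorphisms of the 4-disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
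The top degree cohomology of Kontsevich's even graph complex is the space of trivalent graphs with ordered edges modulo the IHX relation. It has been known to be non-zero only in a few loop orders, found by direct computation. We prove that it is non-zero in loop order $4j+2$ for every $j\geq 1$.

By a theorem of Watanabe, it follows that $\pi_{4j}\Diff_\p(D^4)\otimes\Q$ and $\pi_{4j}\Diff(S^4)\otimes \Q$ are non-zero for every $j\geq 1$. It also follows that in each genus $g=4j+2$ the Dehn twists along some pants decomposition span a non-zero class in $H_{3g-3}(\Mod_g;\Q)$.

The proof uses the action of ribbon graphs on cyclic words. It gives a weight system for graphs with legs, with values in an exterior algebra, under which the gluing of three legs into a vertex becomes a derivation.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{\bf Introduction}

\subsection{On trivalent graphs and the 4-disk}
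Let $\cA_g$ be the rational vector space spanned by connected trivalent graphs of loop order $g$, oriented by an ordering of their edges, modulo the IHX relation (see \S\ref{sec:graphs}). It is the top cohomology group of the $g$-loop part of Kontsevich's even graph complex,
\[
\cA_g=H^{g-3}\big(\GC_2^{g\text{-loop}}\big).
\]
Kontsevich \cite{Ko} used this complex to define characteristic classes of bundles with even-dimensional fibre. Watanabe proved that all the classes coming from trivalent graphs are realized: for every even $d\geq 4$ and every $k\geq 1$ one has \cite[Theorem 1.1]{Wa1}, \cite[Theorem 1.1]{Wa2}
\begin{equation}\label{eq:watanabe}
\dim\ \pi_{(d-3)k}\,B\Diff_\p(D^d)\otimes\Q\ \geq\ \dim \cA_{k+1}.
\end{equation}
The tetrahedron is non-zero in $\cA_3$, and this disproves the 4-dimensional Smale conjecture.

The reach of \eqref{eq:watanabe} depends on the spaces $\cA_g$, and these are very sparse. Computer calculations (see \cite{BM,Wa1,BW}) give
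\[
\begin{array}{c|ccccccccc}
g & 2&3&4&5&6&7&8&9&10\\ \hline
\dim\cA_g & 0&1&0&0&1&0&0&0&1
\end{array}
\]
and have since been carried a little further \cite{Wi2}. This leaves the question whether $\cA_g\neq 0$ for infinitely many $g$. For the odd graph complex the corresponding question is easy, since a simple Lie algebra gives a non-zero weight system in every loop order \cite{BN}. In the even case it has, to our knowledge, remained open.

Much is known about other parts of $H^\bullet(\GC_2)$. The bottom degree is the Grothendieck--Teichm\"uller Lie algebra \cite{Wi1}. A spectral sequence produces infinitely many classes of positive degree \cite{KWZ}, and the Euler characteristic grows faster than exponentially \cite{Bo}. These results do not locate classes in the top degree, which is the degree needed in \eqref{eq:watanabe}. For disks of high even dimension, infinitely many non-zero rational homotopy groups come from the work of Weiss \cite{We}, by methods which do not apply to $D^4$.

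\subsection{From ribbon graphs to a non-vanishing theorem}
We answer the question by writing down explicit classes and a functional which detects them. Let $\Theta_{m,n}$ be the theta graph with $m$ legs attached along its first edge, $n$ legs along its second edge and none along the third. For $j\geq 1$, partition the $6j$ legs of $\Theta_{2j,4j}$ into triples and glue each triple into a vertex. The result is a trivalent graph of loop order $4j+2$. It has the same edges as $\Theta_{2j,4j}$, so it inherits an orientation. Let $Z_j$ be the sum of these graphs over all partitions.

\begin{theorem}\label{thm:main}
For every $j\geq 1$ there is a linear map $W:\cA_{4j+2}\to\Q$, taking integer values on graphs, such that
\[
W(Z_j)=\pm\,\frac{(4j+1)!}{2^{2j-1}}.
\]
In particular $\cA_g\neq 0$ for all $g\geq 6$ with $g\equiv 2 \pmod 4$.
\end{theorem}

Thus the entries $g=6$ and $g=10$ of the table are the first two members of an infinite series. The method also applies to the space $\cB_{g,n}$ of connected graphs of loop order $g$ with $n$ unlabelled legs, which is the top cohomology of a hairy graph complex.

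\begin{theorem}\label{thm:hairy}
Let $h\geq 0$ and $n\geq 3$ have the same parity. Then
\[
\dim\cB_{2h+2,\,n}\ \geq\ \#\{(r,s)\in\mathbb{Z}_{\geq 0}^2\ :\ 2r+3s=n-3\}.
\]
\end{theorem}

The two-loop case $h=0$ is contained in \cite{CCTW}.

\subsection{From graph cohomology to diffeomorphisms and mapping classes}
Combining Theorem \ref{thm:main} with \eqref{eq:watanabe} gives our main application.

\begin{corollary}\label{cor:diff}
For every $j\geq 1$,
\[
\pi_{4j}\Diff_\p(D^4)\otimes\Q\neq 0\qquad\text{and}\qquad \pi_{4j}\Diff(S^4)\otimes\Q\neq 0 .
\]
More generally, $\pi_{(d-3)(4j+1)}B\Diff_\p(D^d)\otimes\Q\neq 0$ for every even $d\geq 4$.
\end{corollary}

The second application concerns the mapping class group $\Mod_g$ of a closed surface. The Dehn twists along the curves of a pants decomposition generate a free abelian subgroup of rank $3g-3$. The image of its fundamental class in $H_{3g-3}(\Mod_g;\Q)$ is called the {\em abelian cycle} of the decomposition.

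\begin{corollary}\label{cor:mod}
If $g\geq 6$ and $g\equiv 2\pmod 4$, then some pants decomposition has a non-zero abelian cycle in $H_{3g-3}(\Mod_g;\Q)$. Moreover, the middle cohomology $H^{3g-3}(\cM_g;\Q)$ has a non-zero quotient of weight $6g-6$.
\end{corollary}

\subsection{Some technical ingredients and their origins}
We start from the idea of Merkulov and Willwacher \cite[\S\S 2.3, 4.2, 4.3]{MW} that a ribbon graph is an operator on cyclic words, with the vertices as inputs and the boundaries as outputs. The two ribbon graphs with one edge act as the bracket and the cobracket of the involutive Lie bialgebra of cyclic words \cite{Ch,Sch}. In their complexes an ordering of the edges goes together with skew-symmetry in the boundaries. For us this means that an even graph with legs has a weight in an {\em exterior} algebra $\Lambda=\wedge(p_0,p_1,p_2,\ldots)$, where $p_m$ records a boundary carrying $m$ legs. This weight system is a sign-twisted version of the $\mathfrak{gl}_N$ weight system of \cite{BN}. The same twist appears in Barannikov's work on matrix algebras with odd trace \cite{Ba}, and the untwisted version was used for lower bounds by Dasbach \cite{Da}.

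Since $p_0\wedge p_0=0$, the weight of a graph without legs sees only ribbon structures with one boundary. We reach those with three boundaries in the following way.

\smallskip

(a) We cut the graph open at one vertex. Modulo IHX the result does not depend on the vertex, and so $\cA_g\cong\cB_{g-2,3}$ (\S 2). This is the even analogue of an observation of Vogel \cite{Vo}.

\smallskip

(b) The sum over all ways of gluing three legs acts on $\Lambda$ by an operator which is a priori of third order. We show that it is the {\em derivation} $p_m\mapsto\binom m3p_{m-3}$ (\S\S 3 and 4). This cancellation is the main new point.

\smallskip

(c) By (b), the computation in any loop order reduces to one in loop order two, where it is a computation with polynomials in three variables (\S 5).

\smallskip

The proofs of Theorems \ref{thm:main} and \ref{thm:hairy} are self-contained. Outside results enter only in the two corollaries.

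\subsection{Some notation}\label{sec:notation}
All vector spaces are over $\Q$. The cyclic word determined by a word $u$ is written $(u)$. Capital Latin letters denote single letters, and $t,u,v,w$ denote words, possibly empty. We omit the wedge sign in exterior products, so that $(u)(v)=-(v)(u)$ and $p_mp_n=-p_np_m$. We use the linear map
\[
\langle\ \rangle:\Q[a,b,c]\longrightarrow\Lambda,\qquad \langle a^ib^jc^k\rangle=p_ip_jp_k .
\]
A permutation of the variables of $f$ multiplies $\langle f\rangle$ by the sign of that permutation.

\section{\bf Trivalent graphs with and without legs}

\subsection{The spaces $\cB_{g,n}$}\label{sec:graphs}
Unless we say otherwise, the vertices of a graph have valency $1$ or $3$. The univalent vertices are called {\em legs}. Loops and multiple edges are allowed. An {\em orientation} is an ordering of all the edges, including those ending in legs, up to an even permutation. We identify isomorphic oriented graphs, and reversing the orientation multiplies a graph by $-1$. In particular, a graph with two parallel edges is zero.

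Let $X$ be an oriented graph with one exceptional vertex of valency $4$. There are three ways to split this vertex into two trivalent vertices joined by a new edge. Orient each of the three graphs by putting the new edge first. The {\em IHX relation} says that their sum is zero.

Let $\cB_{g,n}$ be the span of connected oriented graphs with first Betti number $g$ and $n$ legs, modulo IHX, and put $\cA_g=\cB_{g,0}$. In formulas in $\cB_{g,n}$, {\em a disconnected graph stands for zero}. This is compatible with IHX, because the three terms of a relation are all connected or all disconnected.

\begin{lemma}\label{lem:loop}
If $n\neq 1$, then a graph with a loop is zero in $\cB_{g,n}$.
\end{lemma}

\begin{proof}
We may assume that the graph is connected. Let $e$ be the other edge at the vertex of the loop. Since $n\neq 1$, the far end of $e$ is trivalent. Contract $e$ and write the IHX relation for the resulting 4-valent vertex. One term is the given graph, up to sign. In the two other terms the former loop is parallel to the new edge, so these terms vanish.
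\end{proof}

It therefore makes no difference whether loops are allowed in the definition of $\cA_g$.

\subsection{Gluing legs and cutting vertices}
For three distinct legs $P,Q,R$ of $\Ga$, let $\Ga_{PQR}$ be obtained by identifying them to a single trivalent vertex. The set of edges does not change, and we keep its ordering. Gluing takes IHX relations to IHX relations, so we get a linear map
\[
T:\cB_{g,n}\longrightarrow\cB_{g+2,n-3},\qquad T\Ga=\sum_{\{P,Q,R\}}\Ga_{PQR},
\]
the sum running over three-element sets of legs. In particular
\begin{equation}\label{eq:Z}
T^{2j}\,\Theta_{2j,4j}=(2j)!\ Z_j .
\end{equation}
In the other direction, if $v$ is a trivalent vertex of $\Ga$, let $\Ga^v$ be obtained by separating the three half-edges at $v$, so that each of them ends in a leg. Again the ordering of the edges is kept.

\begin{proposition}\label{prop:cut}
Let $g\geq 3$, and let $\Ga$ be a connected trivalent graph of loop order $g$. The class of $\Ga^v$ in $\cB_{g-2,3}$ does not depend on $v$. The assignment $\Ga\mapsto\Ga^v$ defines an isomorphism $\cA_g\to\cB_{g-2,3}$ whose inverse is $T$.
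\end{proposition}

\begin{proof}
For the first claim it is enough to compare two distinct vertices $v,v'$ joined by an edge $e$. We may assume that $e$ comes first in the orientation. Delete $e$, and separate the remaining half-edges at $v$ and at $v'$. We get an oriented graph $X$, possibly disconnected, with legs $1,2$ coming from $v$ and legs $3,4$ coming from $v'$. Let $J_{ik}=J_{ki}$ be obtained from $X$ by identifying the legs $i$ and $k$ and attaching there a new edge, placed first, which ends in a new leg. Then $\Ga^{v'}=J_{12}$ and $\Ga^v=J_{34}$.

We claim that for each $i$
\begin{equation}\label{eq:slide}
\sum_{k\neq i}J_{ik}=0\qquad\text{in }\cB_{g-2,3}.
\end{equation}
Let $H_i$ be the half-edge at the leg $i$. For any other half-edge $H$ of $X$, attached to a vertex $y$, define a graph $X_H$ as follows. Identify $i$ with $y$, move $H$ and $H_i$ from $y$ to a new vertex, and join this vertex to $y$ by a new edge, placed first. We compute $\sum_{H\neq H_i}X_H$ in two ways.

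First group the terms by vertices. A trivalent vertex contributes an IHX relation, and a leg $k\neq i$ contributes $J_{ik}$. So the sum is the left-hand side of \eqref{eq:slide}.

Next group the terms by edges. Let $H,H'$ be the two halves of an edge $f$ not containing $H_i$. Both $X_H$ and $X_{H'}$ are obtained by attaching $i$ to the midpoint of $f$. Their orientations differ by the exchange of the two pieces of $f$, so they cancel. There remains the term in which $H$ and $H_i$ form an edge. That graph has a loop and vanishes by Lemma \ref{lem:loop}. This proves \eqref{eq:slide}.

Add the equations \eqref{eq:slide} for $i=1,2$ and subtract those for $i=3,4$. The result is $2J_{12}-2J_{34}=0$, which proves the first claim.

Now consider an IHX relation in $\cA_g$. As $g\geq 3$, its three terms have a common vertex away from the new edge. Cutting at this vertex gives an IHX relation again. Hence $\Ga\mapsto\Ga^v$ is well defined on $\cA_g$. It is a left inverse of $T$, since we may cut at the vertex created by $T$. To see that it is a right inverse, take $\Ga$ without loops and let $v$ be a leaf of a spanning tree. Then $\Ga^v$ is connected and $T\Ga^v=\Ga$.
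\end{proof}

\section{\bf Cyclic words and involutive Lie bialgebras}

\subsection{Band operators}
Let $L$ be a finite set of letters. Consider the exterior algebra generated by all cyclic words in these letters, including the empty word. Let $\cF(L)$ be the span of those monomials in which every letter of $L$ occurs exactly once. One may think of a monomial as the boundary of an oriented surface with marked points labelled by $L$.

Attaching a band at two distinct marked points $P,Q$ either splits a boundary circle or merges two of them. Accordingly we define $\be_{PQ}:\cF(L)\to\cF(L\setminus\{P,Q\})$ by
\begin{equation}\label{eq:band}
\be_{PQ}\big((PuQv)\,N\big)=(u)(v)\,N,\qquad\quad \be_{PQ}\big((Pu)(Qv)\,N\big)=(uv)\,N,
\end{equation}
where $N$ is the product of the remaining factors. These are the cobracket and the bracket of cyclic words. The following properties are immediate from \eqref{eq:band}.
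\begin{itemize}
\item[(i)] $\be_{QP}=-\be_{PQ}$.
\item[(ii)] $\be_{PQ}$ is odd: it changes the number of factors by one, and anticommutes with left multiplication by a cyclic word containing neither $P$ nor $Q$.
\item[(iii)] If $Q$ occurs in the monomial $M$, then
\begin{equation}\label{eq:subst}
\be_{PQ}\big((Pw)\,M\big)=M|_{Q\mapsto w}.
\end{equation}
\end{itemize}

The next lemma is the multilinear form of the statement that cyclic words form an involutive Lie bialgebra \cite{Ch,Sch,MW}. Everything below depends on its signs, so we include the verification.

\begin{lemma}\label{lem:anti}
For distinct letters $P,Q,R,S$ one has $\be_{RS}\be_{PQ}=-\be_{PQ}\be_{RS}$.
\end{lemma}

\begin{proof}
Consider a monomial $M$. If no factor of $M$ contains a letter from each of the pairs $\{P,Q\}$ and $\{R,S\}$, the claim follows from (ii). Otherwise, by (i) and the symmetry between the two pairs, we are in one of the following cases. Factors containing none of the four letters are omitted.
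\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|r|r}
M & \be_{RS}\be_{PQ}M & \be_{PQ}\be_{RS}M\\ \hline
(PtRu)(Qv)(Sw) & (uvtw) & -(twuv)\\
(PtRu)(QvSw) & (uv)(wt) & (tw)(vu)\\
(PtQuRv)(Sw) & (vuw)(t) & (t)(uwv)\\
(PtQuRvSw) & -(v)(wu)(t) & -(t)(uw)(v)\\
(PtRuQvSw) & (utwv) & -(twvu)
\end{array}
\]
In every row the last two entries add up to zero.
\end{proof}

\subsection{Tripod operators}
Let $\sigma_P$ be the substitution $P\mapsto P'P''$, where $P'$ and $P''$ are new letters. For distinct $P,Q,R\in L$ put
\[
\tau_{PQR}=\be_{P''R}\,\be_{P'Q}\,\sigma_P:\ \cF(L)\longrightarrow\cF(L\setminus\{P,Q,R\}).
\]
This operator attaches a thickened tripod at the three marked points. It is even, and by Lemma \ref{lem:anti} it commutes with the band operators in all other letters. From \eqref{eq:band} we read off
\begin{align}
\tau_{PQR}\big((Pu)(Qv)(Rw)\big)&=(uvw),\label{eq:t1}\\
\tau_{PQR}\big((PuQv)(Rw)\big)&=-(uw)(v),\label{eq:t2}\\
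\tau_{PQR}\big((PuQvRw)\big)&=(uwv),\label{eq:t3}\\
\tau_{PQR}\big((PuRvQw)\big)&=(u)(v)(w).\label{eq:t4}
\end{align}

\begin{lemma}\label{lem:cyclic}
One has $\tau_{PQR}=\tau_{QRP}$.
\end{lemma}

\begin{proof}
Let $M$ be a monomial, and let $M'$ be obtained from it by renaming $P,Q,R$ as $A',B',C'$. By \eqref{eq:subst},
\[
M=\pm\,\be_{AA'}\be_{BB'}\be_{CC'}\big((PA)(QB)(RC)\,M'\big).
\]
Both tripod operators commute with these three band operators. By \eqref{eq:t1}, they send $(PA)(QB)(RC)$ to $(ABC)$ and to $(BCA)$ respectively, and these are equal.
\end{proof}

So $\tau_{PQR}$ depends only on the cyclic order of the triple, and \eqref{eq:t1}--\eqref{eq:t4} cover all positions of the three letters.

\subsection{The sum of all tripods is a derivation}
Let $\lambda:\cF(L)\to\Lambda$ be the map which replaces each cyclic word of length $m$ by $p_m$. Let $D$ be the even derivation of $\Lambda$ given by
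\[
Dp_m=\binom m3\,p_{m-3},
\]
with $Dp_m=0$ for $m<3$.

\begin{proposition}\label{prop:derivation}
For every $M\in\cF(L)$,
\[
\sum_{\{P,Q,R\}\subset L}\lambda\big((\tau_{PQR}+\tau_{PRQ})M\big)=D\,\lambda(M).
\]
\end{proposition}

\begin{proof}
Let $M$ be a monomial. The left-hand side is a sum over cyclically ordered triples of letters. We sort the triples by the set of factors of $M$ which they meet. Since $\tau$ is even, the remaining factors can be ignored.

\smallskip

{\em Three factors.} By \eqref{eq:t1}, the two cyclic orders on $\{P,Q,R\}$ send $(Pu)(Qv)(Rw)$ to $(uvw)$ and to $-(uwv)$. These words have the same length, so the contributions cancel under $\lambda$.

\smallskip

{\em Two factors.} Let their lengths be $m,n\geq 1$, in this order, and put $r=m+n-3$. A cyclically ordered triple with two letters in the first factor can be written uniquely as $(P,Q,R)$ with $R$ in the second factor. It is determined by $P$, by $R$, and by the length $k\in\{0,\ldots,m-2\}$ of the word $v$ in \eqref{eq:t2}. These triples contribute
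\[
-mn\sum_{k=0}^{m-2}p_{r-k}\,p_k .
\]
For triples with two letters in the second factor we must first exchange the two factors. They contribute
\[
+mn\sum_{k=0}^{n-2}p_{r-k}\,p_k\ =\ -mn\sum_{k=m-1}^{r}p_{r-k}\,p_k,
\]
where we have replaced $k$ by $r-k$. The total is $-mn\sum_{k=0}^{r}p_{r-k}\,p_k$, which is zero by skew-symmetry.

\smallskip

{\em One factor.} Let its length be $m$. There are $\binom m3$ triples whose cyclic order agrees with that of the word, and by \eqref{eq:t3} each contributes $p_{m-3}$. By \eqref{eq:t4}, the triples with the opposite cyclic order contribute
\[
\frac m3\sum_{i+j+k=m-3}p_i\,p_j\,p_k,
\]
which is again zero by skew-symmetry.

\smallskip

The terms that survive replace one factor $p_m$ of $\lambda(M)$ by $\binom m3p_{m-3}$. Their sum is $D\lambda(M)$.
\end{proof}

\section{\bf A ribbon weight system for the even graph complex}

\subsection{Definition}
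Let $\Ga$ be a graph with ordered edges $e_1,\ldots,e_r$ and with set of legs $L$. We use its half-edges and its legs as letters. Make three auxiliary choices: a direction on each edge, an ordering $y_1,\ldots,y_s$ of all the vertices, and a linear ordering of the half-edges at each trivalent vertex. The half-edges can now be listed edge by edge, or vertex by vertex. Let $\epsilon=\pm1$ be the sign of the permutation relating the two lists.

For an edge $e$ directed from the half-edge $H$ to the half-edge $H'$, put $\be_e=\be_{HH'}$. To a leg $P$ with half-edge $A$, and to a trivalent vertex $y$ with half-edges $A,B,C$ in this order, assign
\[
Y_P=(PA),\qquad\quad Y_y=Y(A,B,C):=(ABC)-(ACB).
\]
Define
\begin{equation}\label{eq:Phi}
\widetilde\Phi(\Ga)=\epsilon\ \be_{e_1}\cdots\be_{e_r}\big(Y_{y_1}\cdots Y_{y_s}\big)\in\cF(L),\qquad\quad \Phi(\Ga)=\lambda\widetilde\Phi(\Ga)\in\Lambda .
\end{equation}
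Expanding the factors $Y_y$ amounts to choosing a cyclic order at every vertex. Thus $\Phi(\Ga)$ is a signed sum over the ribbon structures on $\Ga$, in which a boundary carrying $m$ legs gives a factor $p_m$.

\begin{proposition}\label{prop:weight}
Formula \eqref{eq:Phi} does not depend on the auxiliary choices, and defines a linear map $\Phi:\cB_{g,n}\to\Lambda$.
\end{proposition}

\begin{proof}
Reversing an edge changes the signs of both $\epsilon$ and $\be_e$. Exchanging two half-edges at a vertex $y$ changes the signs of both $\epsilon$ and $Y_y$. Exchanging two consecutive vertices changes the sign of the product of the $Y_y$. It also changes $\epsilon$, because all valencies are odd. So $\widetilde\Phi(\Ga)$ depends only on the oriented graph.

A permutation of the edges moves the half-edges in pairs, and so preserves $\epsilon$. By Lemma \ref{lem:anti} it multiplies $\widetilde\Phi(\Ga)$ by its sign.

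It remains to check IHX. Let $A,B,C,E$ be the half-edges at the 4-valent vertex, and let $H,H'$ be the halves of the new edge. Order the half-edges at the two new vertices as $(H,A,B)$ and $(H',C,E)$. The other two splittings arise by permuting $A,B,C$ cyclically, which preserves $\epsilon$. We may apply $\be_{HH'}$ before the other band operators, at the cost of a sign common to the three terms. Write $[u,v]=uv-vu$. Then
\[
\be_{HH'}\big(Y(H,A,B)\,Y(H',C,E)\big)=\big([A,B]\,[C,E]\big)=\big([[A,B],C]\,E\big).
\]
The sum over cyclic permutations of $A,B,C$ vanishes by the Jacobi identity.
\end{proof}

\subsection{Compatibility with gluing}

\begin{theorem}\label{thm:intertwine}
One has $\Phi\circ T=D\circ\Phi$ on every space $\cB_{g,n}$.
\end{theorem}

\begin{proof}
Let $P,Q,R$ be legs of $\Ga$, with half-edges $A,B,C$. Order the vertices of $\Ga$ so that $P,Q,R$ come first. In $\Ga_{PQR}$ put the new vertex first, order its half-edges as $A,B,C$, and keep all the other choices. The two graphs then have the same sign $\epsilon$ and the same band operators. By \eqref{eq:t1},
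\[
(\tau_{PQR}+\tau_{PRQ})\big((PA)(QB)(RC)\big)=(ABC)-(ACB)=Y(A,B,C).
\]
The band operators in \eqref{eq:Phi} involve only half-edges, so they commute with these tripod operators. Therefore
\[
\widetilde\Phi(\Ga_{PQR})=(\tau_{PQR}+\tau_{PRQ})\,\widetilde\Phi(\Ga).
\]
Now apply $\lambda$, sum over $\{P,Q,R\}$, and use Proposition \ref{prop:derivation}.
\end{proof}

\subsection{Example: theta graphs with legs}

\begin{proposition}\label{prop:theta}
If $m+n$ is even and positive, then
\[
\Phi(\Theta_{m,n})=\pm\,2\,\big\langle (a-b)^m(b-c)^n\big\rangle .
\]
\end{proposition}

\begin{proof}
We work up to an overall sign. Suppose that a leg $P$ is attached to an edge, next to its half-edge $H$. The new trivalent vertex has a half-edge $A$ joined to $H$, a half-edge $C$ joined to the half-edge $C'$ of the leg, and a half-edge $H_1$ which takes over the role of $H$. We have
\[
\be_{CC'}\big(Y(C,A,H_1)\,(C'P)\big)=\big(A\,[H_1,P]\big).
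\]
By \eqref{eq:subst}, attaching the leg therefore amounts to the substitution $H\mapsto[H_1,P]$. Only the lengths of words matter for $\Phi$, so we write the same symbol $x$ for all legs. Attaching $m$ legs then amounts to the substitution
\begin{equation}\label{eq:ad}
H\ \longmapsto\ \sum_{i=0}^m(-1)^i\binom mi\,x^i\,H\,x^{m-i}.
\end{equation}

Let the edges of the theta graph be $II'$, $JJ'$ and $KK'$. Put $\be=\be_{KK'}\be_{JJ'}\be_{II'}$ and $Y'=Y(I',J',K')$. From \eqref{eq:band} we get
\begin{equation}\label{eq:thetaword}
\be\big((IuJvKw)\,Y'\big)=(wvu)+(u)(v)(w)=\be\big((IuKvJw)\,Y'\big).
\end{equation}
The second equality follows from the first, since exchanging the edges $JJ'$ and $KK'$ changes the signs of both $\be$ and $Y'$.

We apply \eqref{eq:thetaword} to $(IJK)-(IKJ)$, after the substitution \eqref{eq:ad} for $I$ with $m$ legs and for $J$ with $n$ legs. All the terms $(wvu)$ have length $m+n$. Their coefficients add up to zero, because $m+n>0$. In the other terms, record the lengths of $u,v,w$ by the exponents of $a,b,c$. This gives
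\[
\pm\Phi(\Theta_{m,n})=\big\langle(a-c)^m(b-a)^n\big\rangle-\big\langle(a-c)^m(c-b)^n\big\rangle .
\]
Exchanging $a$ and $c$ in the second bracket turns the right-hand side into
\[
\big(1+(-1)^{m+n}\big)\,\big\langle(a-c)^m(b-a)^n\big\rangle.
\]
Since $m+n$ is even, a cyclic permutation of the variables gives the stated formula.
\end{proof}

\section{\bf Proofs of the main Theorems}

\subsection{Proof of Theorem \ref{thm:hairy}}
Let $\cP_n\subset\Q[a,b,c]$ be the space of homogeneous polynomials of degree $n$ in $a-b$ and $b-c$. The definition of $D$ gives $D\langle f\rangle=\frac16\langle(\p_a^3+\p_b^3+\p_c^3)f\rangle$. The operator $\p_a^3+\p_b^3+\p_c^3-3\p_a\p_b\p_c$ is divisible by $\p_a+\p_b+\p_c$, which kills $\cP_n$. Hence
\begin{equation}\label{eq:D}
D\langle f\rangle=\tfrac12\,\langle\p_a\p_b\p_c f\rangle\qquad\text{for } f\in\cP_n .
\end{equation}
In the coordinates $\xi=a-b$ and $\eta=b-c$ we have $\p_a\p_b\p_c=\p_\xi\p_\eta(\p_\xi-\p_\eta)$. This operator maps $\cP_{n+3}$ onto $\cP_n$, since its transpose is multiplication by a non-zero polynomial. It follows that $D^h\langle\cP_{n+3h}\rangle=\langle\cP_n\rangle$.

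By assumption $n+3h$ is even and positive. So $\Phi(\cB_{2,n+3h})$ contains $\langle\cP_{n+3h}\rangle$, by Proposition \ref{prop:theta}. Theorem \ref{thm:intertwine} now gives
\[
\Phi(\cB_{2h+2,n})\ \supset\ \Phi\big(T^h\cB_{2,n+3h}\big)\ =\ D^h\,\Phi(\cB_{2,n+3h})\ \supset\ \langle\cP_n\rangle .
\]
The space $\langle\cP_n\rangle$ is isomorphic to the space of skew-symmetric polynomials in $\cP_n$. These are the products of $(a-b)(b-c)(c-a)$ with symmetric translation invariant polynomials of degree $n-3$. The symmetric translation invariant polynomials form a polynomial ring on two generators, of degrees $2$ and $3$. The bound follows. \hfill$\Box$

\subsection{Proof of Theorem \ref{thm:main}}
For a connected trivalent graph $\Ga$ of loop order $g\geq 3$ and any vertex $v$, put
\[
W(\Ga)=\text{the coefficient of }p_0p_1p_2\text{ in }\Phi(\Ga^v),
\]
where, as always, a disconnected $\Ga^v$ stands for zero. By Propositions \ref{prop:cut} and \ref{prop:weight}, this defines a linear map $W:\cA_g\to\Q$. It takes integer values on graphs.

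Let $n=2j$ and $f=(a-b)^n(b-c)^{2n}$. By \eqref{eq:Z} and Proposition \ref{prop:cut}, the number $n!\,W(Z_j)$ is the coefficient of $p_0p_1p_2$ in $\Phi(T^{n-1}\Theta_{n,2n})$. By Theorem \ref{thm:intertwine}, Proposition \ref{prop:theta} and \eqref{eq:D},
\[
\Phi\big(T^{n-1}\Theta_{n,2n}\big)=\pm\,2^{2-n}\,\big\langle(\p_a\p_b\p_c)^{n-1}f\big\rangle .
\]
A monomial of $f$ contributes to the coefficient of $p_0p_1p_2$ only if its exponents are $n-1,n,n+1$ in some order. Differentiating such a monomial produces the factor $\frac12(n-1)!\,n!\,(n+1)!$.

The coefficient of $a^ib^{3n-i-k}c^k$ in $f$ is $(-1)^{i+k}\binom ni\binom{2n}k$, and it vanishes for $i=n+1$. The four remaining monomials are as follows.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c}
\text{exponents of }a,b,c & \text{coefficient in }f & \text{sign of the permutation}\\ \hline
(n-1,\ n,\ n+1) & n\binom{2n}{n+1} & +\\
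(n-1,\ n+1,\ n) & -n\binom{2n}{n} & -\\
(n,\ n+1,\ n-1) & -\binom{2n}{n-1} & +\\
(n,\ n-1,\ n+1) & -\binom{2n}{n+1} & -
\end{array}
\]
The last two rows cancel, and the first two add up to $n\binom{2n+1}{n+1}$. Therefore
\[
n!\,W(Z_j)=\pm\,2^{1-n}\,(n-1)!\,n!\,(n+1)!\cdot n\binom{2n+1}{n+1}=\pm\,2^{1-n}\,n!\,(2n+1)! .
\]
Dividing by $n!$ proves the theorem. \hfill$\Box$

\begin{remark}
The congruence on $g$ comes from Proposition \ref{prop:theta}. To reach loop order $2k+2$ one glues $3k$ legs on a theta graph, and the weight of the latter vanishes when $3k$ is odd. This agrees with $\cA_4=\cA_8=0$. We prove no upper bound for $\dim\cA_g$, and nothing about the other residues modulo $4$.
\end{remark}

\subsection{Proof of Corollary \ref{cor:diff}}
Put $k=4j+1$ in \eqref{eq:watanabe} and apply Theorem \ref{thm:main}. For $d=4$, use $\pi_{4j+1}B\Diff_\p(D^4)=\pi_{4j}\Diff_\p(D^4)$ and the standard homotopy equivalence $\Diff(S^4)\simeq O(5)\times\Diff_\p(D^4)$. \hfill$\Box$

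\subsection{Proof of Corollary \ref{cor:mod}}
We use the description of the top weight cohomology of $\cM_g$ due to Chan, Galatius and Payne \cite{CGP}, in the form given by Deligne's weight spectral sequence \cite{De}. Put $N=3g-3$. The spectral sequence of the normal crossings compactification $\overline{\cM}_g$ degenerates at $E_2$. It identifies the weight $2N$ quotient of $H^N(\cM_g;\Q)$ with the kernel of the Gysin map
\[
\bigoplus_{\Ga}\big(H^0(\overline{\cM}_\Ga)\otimes\det E(\Ga)\big)^{\Aut\,\Ga}\longrightarrow
\bigoplus_{X}\big(H^2(\overline{\cM}_X)\otimes\det E(X)\big)^{\Aut\, X}.
\]
Here $\Ga$ and $X$ run over the stable graphs of genus $g$ with $N$ and $N-1$ edges, and $\overline{\cM}_\Ga$, $\overline{\cM}_X$ are the products of the moduli spaces attached to their vertices.

The graphs $\Ga$ are trivalent and $\overline{\cM}_\Ga$ is a point. So the source is the space of functions on oriented trivalent graphs which change sign with the orientation. A graph $X$ has either a 4-valent vertex of genus $0$ or a univalent vertex of genus $1$. In the first case the $X$-component of the Gysin map is the sum over the three boundary points of $\overline{\cM}_{0,4}$, which is the IHX relation. In the second case it is a multiple of the value on a graph with a loop. By Lemma \ref{lem:loop}, the kernel is the dual of $\cA_g$. Thus $W$ is the image of a class $\omega\in H^N(\cM_g;\Q)=H^N(\Mod_g;\Q)$, and the weight $2N$ quotient is non-zero.

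The map to this quotient is the iterated residue. Up to a non-zero constant, its $\Ga$-component is the evaluation on the torus $|z_1|=\cdots=|z_N|=\varepsilon$, where the $z_i$ are the parameters smoothing the nodes of the curve with dual graph $\Ga$. The loop around $z_i=0$ is the Dehn twist along the $i$-th vanishing cycle. So this torus represents the abelian cycle of the pants decomposition dual to $\Ga$. By Theorem \ref{thm:main} we have $W(\Ga)\neq 0$ for some term $\Ga$ of $Z_j$, and $\omega$ is then non-zero on the corresponding abelian cycle. \hfill$\Box$

\end{document}
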